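\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\Reach}{\mathrm{Reach}}
\newcommand{\fhw}{\mathrm{fhw}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{^{\mathsf T}}

\title{Counting Faster than DAG-Treewidth\\ and Fractional Hypertree Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bressan's algorithm counts the homomorphisms from a fixed pattern $H$ to an $n$-vertex graph of bounded degeneracy in $\Ot(n^{\tau})$ time, where $\tau$ is the DAG-treewidth of $H$. Paul-Pena and Seshadhri asked whether $\tau=2$ is a barrier to subquadratic counting, and went below it for patterns with at most nine vertices.

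We prove that the exponent $\tau$ is not optimal for any pattern with $\tau\ge2$. Each such pattern can be counted deterministically in $O(n^{\tau-\eps})$ time for some $\eps=\eps(H)>0$. In particular, every pattern of DAG-treewidth two can be counted in truly subquadratic time. This follows from a theorem about arbitrary joins: the answers to any fixed cyclic join query of fractional hypertree width $w$, on tables of size $N$, can be counted in $O(N^{w-\eps})$ time.

The algorithm never writes down the largest tables of the usual dynamic program. It represents them by short products of weighted permutation matrices, and it sums such a product in time polynomially smaller than its dimension.
\end{abstract}

\section{Introduction}\label{sec:intro}

Counting the occurrences of a small pattern graph $H$ in a large input graph $G$ is a basic problem in algorithms, databases and network analysis. We write $\Hom_H(G)$ for the number of homomorphisms from $H$ to $G$, and $\Sub_H(G)$ for the number of subgraphs of $G$ isomorphic to $H$. The pattern is fixed. The input has $n$ vertices and degeneracy $\kappa$.

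Since the work of Chiba and Nishizeki~\cite{CN}, much attention has gone to inputs of bounded degeneracy. The general algorithm in this setting is due to Bressan~\cite{Br}. It takes $\Ot(n^{\tau(H)})$ time, where the integer $\tau(H)$ is the \emph{DAG-treewidth} of $H$. The case $\tau(H)=1$ is understood. It occurs exactly when $H$ has no induced cycle of length six or more, and under a conjecture on triangle detection no other pattern has a near-linear algorithm~\cite{BPS,BGLSS}.

The next value is two. Gishboliner, Levanzov, Shapira and Yuster~\cite{GLSY} count homomorphic cycles in subquadratic time. Paul-Pena and Seshadhri~\cite{PS} do so for all patterns with at most nine vertices. They ask whether DAG-treewidth two is a barrier in general, and they conjecture that a certain ten-vertex pattern needs quadratic time. This leads to the following question.

\smallskip
\emph{Does some pattern of DAG-treewidth two need quadratic time? Is the exponent $\tau(H)$ optimal for any pattern with $\tau(H)\ge2$?}
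\smallskip

We show that both answers are no. Two features of the question make it of wider interest.

\smallskip
\textbf{Widths as exponents:} Bressan's algorithm is a dynamic program over a tree decomposition of a hypergraph. For a general join query with tables of size $N$, this method takes $\Ot(N^w)$ time, where $w$ is the fractional hypertree width~\cite{GM,NPRR}. This is the standard bound for counting the answers to a join. It has been improved for many queries, and one would like to know whether it is the right exponent for any cyclic query.

\smallskip
\textbf{Large intermediate tables:} Fast matrix multiplication can speed up one step of a dynamic program when the input and output of that step are small. Here the tables passed between bags may have $N^w$ entries, and many such bags may follow each other. No improvement of the individual steps helps as long as these tables are written down.

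\subsection{Main Results}

The \emph{spasm} of $H$ is the set of simple graphs obtained from $H$ by repeatedly identifying non-adjacent vertices.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\tau\ge2$ and let $H$ be a pattern of DAG-treewidth at most $\tau$. There are $\eps>0$, a polynomial $f$, and a deterministic algorithm that computes $\Hom_H(G)$ in time $f(\kappa)\,n^{\tau-\eps}$. The same holds for $\Sub_H(G)$ if every graph in the spasm of $H$ has DAG-treewidth at most $\tau$.
\end{theorem}

The proof also shows that every pattern one vertex away from the linear-time class is subquadratic.

\begin{corollary}\label{cor:apex}
Suppose that one vertex of $H$ lies on all of its induced cycles of length at least six. Then $\Hom_H(G)$ can be computed in time $f(\kappa)\,n^{2-\eps}$ for some $\eps>0$ and some polynomial $f$.
\end{corollary}

\subsubsection{Counting the answers to joins}

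Both statements come from a theorem that makes no reference to degeneracy. A join query is a hypergraph $\cQ$, and an instance supplies a table for each hyperedge. The query is \emph{cyclic} exactly when its fractional hypertree width $\fhw(\cQ)$ exceeds one.

\begin{theorem}\label{thm:join}
Let $w>1$ and let $\cQ$ be a hypergraph with $\fhw(\cQ)\le w$. There are $\eps>0$ and a deterministic algorithm that counts the answers to $\cQ$, on tables of at most $N$ tuples each, in time $O(N^{w-\eps})$. The tuples may carry integer weights of $O(\log N)$ bits.
\end{theorem}

For example, let $H$ consist of two vertices joined by any fixed number of internally disjoint paths. Then $\fhw(H)\le2$, so $\Hom_H(G)$ can be computed in $O(m^{2-\eps})$ time for \emph{every} graph $G$ with $m$ edges. Three paths of length three already fall outside the family of subquadratic patterns that Bringmann and Gorbachev~\cite{BG} obtain for listing.

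As a second example, the copies of any hypergraph with fractional edge cover number at most two can be counted in subquadratic time. Indeed, inclusion--exclusion reduces this to joins obtained by identifying vertices, and identification does not raise the cover number. This includes the hypergraph $\mathcal H_\triangle$ that is conjectured in~\cite{PS} to need quadratic time.

Our results have three limits. First, $\eps$ is extremely small, and the algorithm is not practical. Second, $\eps$ depends on the query. A single $\eps$ for all queries of width two would solve Orthogonal Vectors in dimension $c\log N$ in time $O(N^{2-\eps})$ for every $c$: cut the vectors into $2c$ pieces, and use the hyperedges $\{a_1,\dots,a_{2c}\}$, $\{b_1,\dots,b_{2c}\}$ and all $\{a_i,b_i\}$. Third, we do not classify all subquadratic patterns, and we do not improve on submodular width~\cite{Marx} when it is smaller than $\fhw$.

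\subsection{Main Ideas}

\subsubsection{Expensive bags are reversible}

We first split the input by degrees. After that, either the relevant assignments of a bag can be listed in $N^{w-\delta}$ time, or they lie in a Cartesian product of size about $N^w$ whose factors have size at most $N$. In the second case we view an assignment as a string of about $w\log N$ bits.

Suppose that the table passed between two such bags is also of nearly full size. Then moving from one bag to the other is nearly a bijection, and it can be carried out one factor at a time. Each step is a weighted permutation that ignores a constant fraction of the bits. We call such a step a \emph{gate}. Multiplying by a small table is also a gate. So a large table has a short description, and the task is to compute partial sums of a vector $F_L\cdots F_1\one$, where the $F_i$ are gates.

\subsubsection{Symmetrize and subtract}

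Let a group $\Gamma$ of size $K$ act freely on the bit strings, by permutations $g_z$. The matrix $\sum_z g_z$ has rank a factor $K$ below its dimension. If we insert such a sum between consecutive gates, every intermediate vector becomes $K$ times shorter. The price is a collection of unwanted terms, indexed by $z\ne0$, which we must subtract.

We let $g_z$ exchange bits ignored by one gate with bits ignored by the next, at the positions given by a codeword. In each unwanted term, two consecutive gates then ignore many of the same bits, so they merge into one gate. This gives an induction on $L$.

\subsubsection{Crossing one gate}

It remains to apply a gate to a shortened vector without expanding it. This is the product of an arbitrary sparse matrix with a dense one, at an arbitrarily low polynomial density.

We use the same identity again. We write the sparse matrix as a sum of weighted permutations, route each of them through a Bene\v{s} network with $r$ digits, and symmetrize between every two layers. The shortened layers have small blocks, so rectangular matrix multiplication applies them almost optimally. The groups used in the different layers are parts of \emph{one} linear code. As a result, every unwanted term splits into blocks that are smaller by a fixed polynomial factor, however large $r$ is. We can therefore take $r$ so large that the overhead of matrix multiplication falls below the saving.

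\subsection{Related Work}

The connection between subgraph counts and homomorphism counts is developed by Curticapean, Dell and Marx~\cite{CDM}. Bressan and Roth~\cite{BR} classify the pattern classes for which counting subgraphs in degenerate graphs is fixed-parameter tractable. Bressan, Lanzinger and Roth~\cite{BLR} study the hypergraph of reachability sets, which we use in Section~\ref{sec:patterns}. Paul-Pena and Seshadhri~\cite{PS} reduce small patterns to a few hypergraphs and treat each by a separate algorithm.

For joins, the fractional edge cover bound and fractional hypertree width come from~\cite{AGM,GM}. Partitioning by degrees, which goes back to Alon, Yuster and Zwick~\cite{AYZ}, leads to submodular width~\cite{Marx,ANS}. Abo Khamis, Hu and Suciu~\cite{AHS} combine this with matrix multiplication. These methods improve on $\fhw$ for many queries. To our knowledge, no earlier result does so for all cyclic queries. Our Lemma~\ref{lem:box} is in the spirit of the stability theorem for the Loomis--Whitney inequality of Ellis, Friedgut, Kindler and Yehudayoff~\cite{EFKY}.

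The closest earlier work is the refutation of the hyperclique hypothesis by Alman, Li, Pant, Pratt and Williams~\cite{ALPPW} and, for 3-uniform hypergraphs, by Chan, Itakura, Ma and Yu~\cite{CIMY}; see also~\cite{kwise}. The first of these proves Theorem~\ref{thm:join} for the Loomis--Whitney joins, which have a single bag. We take from it the idea of writing the identity as a low-rank part plus terms that exchange indices, so that two factors merge. Decompositions of this kind go back to Hrube\v{s}~\cite{Hr}. In our terms, hypercliques are the case of Theorem~\ref{thm:gates} in which all gates are diagonal. Joins with many bags require gates that permute.

Alman and Vassilevska Williams~\cite{AV} compute prescribed entries of thin matrix products faster than was known before, and~\cite{dual} extends this beyond the dual exponent. By transposition, these problems are related to our sparse-by-dense product (Theorem~\ref{thm:sparse}). We prove that theorem because we need it at all polynomial densities and widths. We claim no priority for it in the ranges those papers cover.

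\subsection{Paper Organization}

Section~\ref{sec:prelim} collects definitions and standard tools. Section~\ref{sec:sparse} multiplies sparse matrices by dense ones, and Section~\ref{sec:gates} sums products of gates. Section~\ref{sec:join} proves Theorem~\ref{thm:join}. Section~\ref{sec:patterns} derives the results for bounded degeneracy graphs. The appendix contains the proofs of the standard tools.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base two, and $\Ot$ hides polylogarithmic factors. We work on a word RAM. All integers have a number of bits logarithmic in the instance size, so arithmetic takes constant time. Hidden constants may depend on all fixed parameters, and we assume that instances are sufficiently large.

\paragraph*{Patterns and DAG-treewidth}
A graph of degeneracy $\kappa$ has an acyclic orientation with outdegrees at most $\kappa$, computable in linear time~\cite{MB}. For an acyclic orientation $\vec H$ of the pattern, $\Reach(B)$ is the set of vertices reachable from $B$, including $B$ itself.

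A \emph{DAG-tree decomposition} of $\vec H$ is a tree whose nodes are sets of sources. Every source occurs in some node, and $\Reach(B_1)\cap\Reach(B_2)\subseteq\Reach(B)$ whenever $B$ lies on the path from $B_1$ to $B_2$. Its width is the largest size of a node. The DAG-treewidth $\tau(H)$ is the maximum, over all acyclic orientations, of the minimum width~\cite{Br}.

\paragraph*{Joins}
Let $\cQ=(V,E)$ be a hypergraph in which every vertex lies in a hyperedge. An instance gives, for each $e\in E$, a table $R_e$ of assignments to $e$ with integer weights $f_e$. We put $f_e=0$ outside $R_e$. An \emph{answer} is an assignment $x$ to $V$ whose restriction $x_e$ lies in $R_e$ for every $e$. We wish to compute $\sum_x\prod_e f_e(x_e)$. The projection of $R_e$ to $S\subseteq e$ is written $\pi_SR_e$.

A \emph{tree decomposition} of $\cQ$ is a tree of subsets of $V$, called bags. Each hyperedge lies in a bag, and the bags containing any given vertex form a subtree. We have $\fhw(\cQ)\le w$ if there is a tree decomposition in which every bag has a \emph{fractional edge cover} of weight at most $w$. This is a nonnegative weighting of $E$, of total weight at most $w$, that gives each vertex of the bag weight at least one.

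\paragraph*{Matrices}
A matrix is \emph{$d$-sparse} if each row and each column has at most $d$ nonzero entries. A square $1$-sparse matrix is \emph{monomial}. It is the product of a permutation matrix and a diagonal matrix. Sparse matrices are stored as lists of nonzero entries.

We use Strassen's $O(b^{2.81})$ algorithm~\cite{St} and the following classical bound on rectangular multiplication, usually written $\lim_{c\to\infty}(\omega(1,1,c)-c)=1$.

\begin{lemma}[Lotti and Romani~\cite{LR}]\label{lem:rect}
For every $\eta>0$ there is $c(\eta)\ge1$ such that a $b\times b$ matrix can be multiplied by a $b\times D$ matrix in $O(b^{1+\eta}D)$ operations whenever $D\ge b^{c(\eta)}$.
\end{lemma}

These are recursive bilinear algorithms with fixed rational coefficients. After denominators are cleared, they lengthen integer inputs by only $O(\log b)$ bits. The next three lemmas are standard and are proved in the appendix.

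\begin{lemma}\label{lem:route}
The following decompositions can be computed in near-linear time.
\begin{enumerate}
\item[(a)] A square $d$-sparse matrix is a sum of $d$ monomial matrices.
\item[(b)] For fixed $r$, a permutation of $[s]^r$ is a product of $2r-1$ permutations, each of which changes only one coordinate. These coordinates are $1,2,\dots,r,\dots,2,1$, in this order.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:color}
Given $m$ sets of size at most $d$, we can color their elements with $Q$ colors in time $\Ot(Qmd)$ so that each set has $O(d/Q+\log(mQ))$ elements of each color.
\end{lemma}

\begin{lemma}\label{lem:code}
For $\lambda\le\theta/8$, we can find in time $O(2^{2\theta})$ a linear map $\mathcal E:\FF_2^\lambda\to\FF_2^\theta$ such that $\mathcal E(z)$ has more than $\theta/4$ ones for every $z\ne0$.
\end{lemma}

\paragraph*{Swap actions}
Consider bit strings with three disjoint groups of positions, of sizes $\theta$, $\theta$ and $\lambda\le\theta/8$. For $z\in\FF_2^\lambda$, define $g_z$ as follows. It exchanges the $j$-th bits of the first two groups whenever $\mathcal E(z)_j=1$, and it adds $z$ to the third group. We call this the \emph{swap action} on these positions. It satisfies $g_zg_{z'}=g_{z+z'}$. For $z\ne0$, the map $g_z$ has no fixed point and exchanges more than $\theta/4$ pairs of positions.

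We identify permutations with their matrices. Suppose that a group $\Gamma$ acts freely on a set. Its \emph{orbit matrix} $S$ has one row for each orbit, equal to the indicator vector of that orbit. Then
\begin{equation}\label{eq:orbit}
S\tr S=\sum_{z\in\Gamma}g_z .
\end{equation}

\section{Multiplying sparse matrices by dense matrices}\label{sec:sparse}

\begin{theorem}\label{thm:sparse}
For every $\ell\ge1$ there is $\eps>0$ with the following property. If $B\le d^\ell$ and $D\ge d$, then a $d$-sparse $B\times B$ matrix $A$ can be multiplied by a $B\times D$ matrix $X$ in time $O(BDd^{1-\eps})$.
\end{theorem}

\begin{proof}
By splitting the columns of $X$ we may assume $D=d$, so the goal is time $O(Bd^{2-\eps})$. We use induction on $\ell\in\{1,1+\frac1{20},1+\frac2{20},\dots\}$, always with $\eps\le\frac1{20}$. If $B\le d$, then $\lceil d/B\rceil$ calls to Strassen's algorithm take time $O(Bd^{1.81})$. This settles $\ell=1$.

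Now let $d<B\le d^\ell$, and let $\eps'$ be the constant for $\ell-\frac1{20}$. Define the constants
\[
\eta=\frac{\eps'}{8(\ell+1)},\qquad r=\lceil(\ell+1)c(\eta)\rceil,\qquad t=2r-1,\qquad \eps=\frac{\eps'}{8r},
\]
and the parameters
\[
\theta=\lfloor\tfrac14\log d\rfloor,\qquad Q=2^\theta,\qquad \lambda=\lfloor2\eps\log d\rfloor,\qquad K=2^\lambda .
\]
Thus $K=\Theta(d^{2\eps})$ and $K^{2r}\le d^{\eps'/2}\le d^{1/40}$. In particular $2r\lambda\le\theta/8$.

\medskip\noindent\emph{Step 1: factoring $A$.}
We color the rows and columns of $A$ with strings in $\{0,1\}^\theta$. To color the columns, apply Lemma~\ref{lem:color} to the supports of the rows, together with a partition of the columns into $\lceil B/d\rceil$ sets of size at most $d$. Color the rows symmetrically. Each color class then has size $O(B/Q)$, and the submatrix with row color $a$ and column color $c$ is $O(d/Q)$-sparse.

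Pad all classes with zero rows or columns to a common size $s^r=O(B/Q)$. Then $s\le d^{\ell/r}$. Rows are now indexed by pairs $(a,b)$ and columns by pairs $(c,b)$, with $b\in[s]^r$.

By Lemma~\ref{lem:route}(a), each of these submatrices is a sum of $d'$ monomial matrices, where $d'=\Theta(d/Q)$ is a power of two. Index them by bit strings $\alpha$ of length $\log d'\ge2r\lambda$. Let $W$ be the set of all tuples $(a,c,\alpha,b)$, so that
\[
|W|=Q^2d's^r=O(Bd).
\]
Let $P$ be the $W\times W$ matrix that is the direct sum of all these monomial matrices. Then $A=\Out\cdot P\cdot\In$. Here $\In$ copies coordinate $(c,b)$ to every coordinate $(a,c,\alpha,b)$, and $\Out$ adds coordinate $(a,c,\alpha,b)$ into coordinate $(a,b)$.

By Lemma~\ref{lem:route}(b), we have $P=P_t\cdots P_1$, with the weights placed in $P_1$. Each $P_i$ is monomial, preserves $(a,c,\alpha)$, and changes only one prescribed coordinate of $b$. This step takes time $\Ot(BdQ)$.

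\medskip\noindent\emph{Step 2: symmetrizing.}
Let $\Gamma=\FF_2^{2r\lambda}$ act on $W$ by the swap action on $a$, $c$ and $2r\lambda$ of the bits of $\alpha$. Split the coordinates of $\Gamma$ into $t+1$ groups of size $\lambda$, so that $\Gamma=\Gamma_0\oplus\dots\oplus\Gamma_t$. Let $S_i$ be the orbit matrix of $\Gamma_i$, and define
\[
R=(\Out\,S_t\tr)\,(S_tP_tS_{t-1}\tr)\cdots(S_1P_1S_0\tr)\,(S_0\,\In).
\]
By~\eqref{eq:orbit}, $R=\sum_{z\in\Gamma}A_z$, where for $z=z_0+\dots+z_t$ with $z_i\in\Gamma_i$ we put
\[
A_z=\Out\;g_{z_t}P_t\,g_{z_{t-1}}\cdots g_{z_1}P_1\,g_{z_0}\;\In .
\]
Since $A_0=A$, we have $AX=RX-\sum_{z\ne0}A_zX$.

\medskip\noindent\emph{Step 3: the terms with $z\ne0$.}
The product between $\Out$ and $\In$ is monomial. Each row of $\Out$ and each column of $\In$ has $Qd'$ ones. So $A_z$ is $O(d)$-sparse, and we can construct it in time $\Ot(Bd)$.

Every $P_i$ preserves $(a,c,\alpha)$, so the product acts on this triple as $g_z$. Fix $\lceil\theta/4\rceil$ positions $j$ with $\mathcal E(z)_j=1$. In every nonzero entry of $A_z$, the row color agrees with the column color at these positions. Hence $A_z$ is block diagonal, with square blocks of order
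\[
Qs^r/2^{\lceil\theta/4\rceil}=O(Bd^{-1/16})\le d^{\ell-1/20}.
\]
These orders sum to $O(B)$. By Lemma~\ref{lem:route}(a), each block is a sum of $O(1)$ matrices that are $d$-sparse. The induction hypothesis therefore computes $A_zX$ in time $O(Bd^{2-\eps'})$. There are fewer than $K^{2r}$ terms, so together they take time $O(Bd^{2-\eps'/2})$.

\medskip\noindent\emph{Step 4: the product $RX$.}
We apply the factors of $R$ from right to left. All intermediate matrices have $|W|/K$ rows and $d$ columns.

Choose a representative $(a,c,\alpha,b)$ in each orbit of $\Gamma_0$. The corresponding row of $S_0\,\In\,X$ is a sum of $K$ rows of $X$, and it depends only on $(a,c,b)$. We compute it once for each such triple and then copy it. This takes time
\[
O(Q^2s^rKd+|W|d/K)=O(BQKd+Bd^2/K).
\]
The last factor $\Out\,S_t\tr$ has the same cost. We first add together the rows whose representatives have the same $(a,c,b)$, and then add each sum to its $K$ destinations.

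Consider a middle factor $S_iP_iS_{i-1}\tr$. An orbit of $\Gamma_{i-1}\oplus\Gamma_i$ on the triples $(a,c,\alpha)$ consists of $K$ orbits of $\Gamma_{i-1}$, and also of $K$ orbits of $\Gamma_i$. The factor is therefore block diagonal, with one block for each such orbit and each value of the $r-1$ coordinates of $b$ that $P_i$ preserves. There are $|W|/(K^2s)$ blocks, each of order $Ks\le d^{(\ell+1)/r}$.

Our constants give $d\ge(Ks)^{c(\eta)}$ and $(Ks)^\eta\le d^{\eps}$. We write out each block as a dense matrix and use Lemma~\ref{lem:rect}. The time is
\[
O\Big(\frac{|W|}{K^2s}\,(Ks)^{1+\eta}\,d\Big)=O\big(Bd^2\,(Ks)^\eta/K\big)=O(Bd^{2-\eps}).
\]
There are $O(1)$ factors, and all the earlier costs are within this bound.
\end{proof}

\section{Summing products of gates}\label{sec:gates}

In this section, vectors are indexed by strings of $p$ bits. We write $M=2^p$, and $\one$ is the all-ones vector.

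\begin{definition}
A \emph{gate} is an $M\times M$ matrix of the form $F'\otimes I$. Here $I$ is the identity on a specified set of \emph{idle} bits, and $F'$ is a monomial matrix on the other bits. The gate is stored as the list of entries of $F'$. It is a \emph{$\gamma$-gate} if at least $\gamma p$ bits are idle. A \emph{$\gamma$-program} of length $L$ is a sequence of $\gamma$-gates $F_1,\dots,F_L$. It represents the vector $F_L\cdots F_1\one$.
\end{definition}

We use two simple facts. If two gates have a common set of idle bits, then their product is a gate with those idle bits. If $g$ permutes the bit positions and flips some of the bits, then $gFg^{-1}$ is a gate whose idle positions are the images of those of $F$.

\begin{lemma}\label{lem:product}
If $v$ and $v'$ have $\gamma$-programs of lengths $L$ and $L'$, then their entrywise product has a $\gamma$-program of length $L+2L'$. It can be constructed in time $\Ot(M^{1-\gamma})$.
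\end{lemma}

\begin{proof}
Let $v'=F_{L'}\cdots F_1\one$. Write each $F_i$ as a permutation gate $P_i$ times a diagonal gate, both with the same idle bits. Then $F_{L'}\cdots F_1P_1^{-1}\cdots P_{L'}^{-1}$ is diagonal and maps $\one$ to $v'$. Apply it to $v$.
\end{proof}

For a set $J$ of bits, let $\Sigma_Jv$ be the vector, indexed by the remaining bits, obtained by summing $v$ over the bits in $J$.

\begin{theorem}\label{thm:gates}
For every $L\ge1$ and $\gamma>0$ there is $\eps=\eps(L,\gamma)\in(0,\gamma/2]$ with the following property. Given a $\gamma$-program of length at most $L$ for a vector $v$, and a set $J$ of at least $\gamma p$ bits, we can compute $\Sigma_Jv$ in time $O(M^{1-\eps})$.
\end{theorem}

\begin{proof}
We use induction on $L$. By adding identity gates we may assume $v=F_L\cdots F_1\one$. Let $\gamma'=\gamma/(20L)$. Put $\eps'=\eps(L-1,\gamma')$ if $L>1$, and $\eps'=\gamma'/2$ if $L=1$. Define
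\[
\theta=\Big\lfloor\frac{\gamma p}{4L}\Big\rfloor,\qquad \lambda=\Big\lfloor\frac{\eps'p}{2L}\Big\rfloor,\qquad K=2^\lambda .
\]
Then $\lambda\le\theta/8$ and $\theta/4\ge\gamma'p$. Choose the following pairwise disjoint sets of positions:
\begin{itemize}
\item for $1\le i\le L$, three sets $C_i,I_i^-,I_i^+$, each consisting of $\theta$ idle bits of $F_i$;
\item for $0\le i\le L$, a set $T_i$ of $\lambda$ bits, with $T_L\subseteq J$.
\end{itemize}
Their total size is at most $4L\theta\le\gamma p$, so a greedy choice works.

For $0<i<L$, let $\Gamma_i=\FF_2^\lambda$ act by the swap action on $I_i^+$, $I_{i+1}^-$ and $T_i$. Let $\Gamma_0$ and $\Gamma_L$ be copies of $\FF_2^\lambda$ that act by addition on $T_0$ and $T_L$. Let $S_i$ be the orbit matrix of $\Gamma_i$. Then $S_0\tr\one=\one$ and $S_L=\Sigma_{T_L}$. By~\eqref{eq:orbit},
\begin{equation}\label{eq:gates}
(S_LF_LS_{L-1}\tr)\cdots(S_1F_1S_0\tr)\one
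=\sum_{g_1,\dots,g_{L-1}}\Sigma_{T_L}\,F_Lg_{L-1}F_{L-1}\cdots g_1F_1\one ,
\end{equation}
where $g_i$ ranges over the permutations given by $\Gamma_i$. Sum both sides over the bits in $J\setminus T_L$. The term in which every $g_i$ is the identity becomes $\Sigma_Jv$. We compute the left side and subtract all the other terms.

\medskip\noindent\emph{The left side.}
The bits in $C_i$ are idle for $F_i$ and for all the group actions. Hence $S_iF_iS_{i-1}\tr=A_i\otimes I$, with the identity acting on $C_i$. The matrix $A_i$ has order $B=M/(K2^\theta)$. It is $K$-sparse, because $F_i$ is monomial and each orbit has $K$ elements. We can construct it in time $\Ot(M/2^\theta)$.

Applying $A_i\otimes I$ to a vector means multiplying $A_i$ by a matrix with $D=2^\theta\ge K$ columns. We also have $B\le M\le K^{\ell}$ for the constant $\ell=4L/\eps'$. By Theorem~\ref{thm:sparse}, this takes time $O(BDK^{1-\eps''})=O(M/K^{\eps''})$ for a constant $\eps''>0$. Rearranging the vector between factors, and the final summation, take time $\Ot(M/K)$.

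\medskip\noindent\emph{The other terms.}
There are none if $L=1$. Otherwise, fix a term in which some $g_j$ is not the identity. Put $h_L=I$ and $h_i=h_{i+1}g_i$, and let $\tilde F_i=h_iF_ih_i^{-1}$. Since $h_1\one=\one$, we have
\[
F_Lg_{L-1}F_{L-1}\cdots g_1F_1\one=\tilde F_L\cdots\tilde F_1\one .
\]
The map $g_j$ sends more than $\theta/4$ positions of $I_j^+$ into $I_{j+1}^-$. So $g_jF_jg_j^{-1}$ and $F_{j+1}$ have at least $\gamma'p$ idle bits in common. Conjugating by $h_{j+1}$ shows the same for $\tilde F_j$ and $\tilde F_{j+1}$.

We multiply these two gates in time $\Ot(M^{1-\gamma'})$ and obtain a $\gamma'$-program of length $L-1$. The induction hypothesis computes its sum over $J$ in time $O(M^{1-\eps'})$. There are at most $K^{L-1}\le M^{\eps'/2}$ terms, so their total cost is $O(M^{1-\eps'/2})$.

Both parts take polynomially less time than $M$, which proves the theorem.
\end{proof}

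\section{Reducing joins to gates}\label{sec:join}

We now prove Theorem~\ref{thm:join}. Fix $\cQ=(V,E)$ with $k=|V|$, and fix a tree decomposition in which every bag has a fractional edge cover of weight at most $w$.

\subsection{Splitting by degrees}

For a tuple $x\in R_e$ and a set $S\subseteq e$, let $a_S$ be the logarithm, rounded down, of the number of tuples of $R_e$ that agree with $x$ on $S$. Partition $R_e$ into classes according to the vector $(a_S)_{S\subseteq e}$. The required sum splits into polylogarithmically many sums, one for each choice of a class in each table. We fix one choice, and from now on $R_e$ denotes the chosen class.

Put $h_e(S)=(a_\emptyset-a_S)/\log N$, and write $h_e(U\mid S)=h_e(U\cup S)-h_e(S)$. The function $h_e$ is monotone, with $h_e(\emptyset)=0$ and $h_e(e)\le1$. For $S\subseteq U\subseteq e$,
\begin{equation}\label{eq:degree}
\text{each tuple of }\pi_SR_e\text{ has fewer than }2N^{h_e(U\mid S)}\text{ extensions in }\pi_UR_e .
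\end{equation}
Indeed, each extension accounts for at least $2^{a_U}$ tuples of the original table, and together they account for fewer than $2^{a_S+1}$.

A \emph{plan} is a sequence of steps $(e_j,S_j,U_j)$ with $S_j\subseteq U_j\subseteq e_j$ and $S_j\subseteq U_1\cup\dots\cup U_{j-1}$. Its cost is $\sum_jh_{e_j}(U_j\mid S_j)$. For $X\subseteq V$, let $\sigma(X)$ be the least cost of a plan with $X\subseteq\bigcup_jU_j$. Steps that add no new vertex can be dropped, so at most $k$ steps are needed.

We can execute a plan by extending a list of partial assignments one step at a time, discarding inconsistent extensions. By~\eqref{eq:degree}, this gives a list $\Lambda_X$ of $O(N^{\sigma(X)})$ assignments to $X$ that contains the restriction of every answer. The time is $\Ot(N+N^{\sigma(X)})$.

\subsection{Boxes}

We enlarge the tree decomposition by nodes called \emph{links}:
\begin{itemize}
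\item subdivide each tree edge by a link equal to the intersection of its two bags;
\item for each $e\in E$, attach a leaf link equal to $e$ to a bag containing $e$;
\item attach an empty link to any bag, and make it the root.
\end{itemize}
This is still a tree decomposition. The word \emph{bag} will refer only to the original nodes. Each link is a subset of its one or two adjacent bags.

An \emph{exact cover} of a node $X$ is a finite family of sets $S_i\subseteq e_i\cap X$, with $e_i\in E$ and weights $y_i>0$, such that
\[
\sum_iy_i\le w\qquad\text{and}\qquad\sum_{i:\,u\in S_i}y_i=1\quad\text{for every }u\in X .
\]
Every bag has one. Start from a fractional edge cover. If a vertex $u$ has total weight $c>1$, split each set containing $u$ into two copies, with fractions $1/c$ and $1-1/c$ of its weight, and delete $u$ from the second. Fix an exact cover for every bag. For a link, restrict the covers of its adjacent bags to the link and take their union, halving the weights if there are two bags.

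Two vertices of a node belong to the same \emph{atom} if they lie in the same sets $S_i$. By construction, each atom of a link lies within an atom of each adjacent bag. For every atom $A$ of $X$, fix a hyperedge $e_A=e_i$ with $A\subseteq S_i$. Define
\[
\Omega_X=\prod_{A\text{ atom of }X}\pi_AR_{e_A},\qquad \beta(X)=\sum_{A\text{ atom of }X}h_{e_A}(A).
\]
The \emph{box} $\Omega_X$ contains the restriction of every answer, and it has size $O(N^{\beta(X)})$. Adding the atoms separately gives a plan, so $\sigma(X)\le\beta(X)$. The next lemma shows that the box is not much larger than $N^w$ unless there is a cheap plan.

\begin{lemma}\label{lem:box}
There is a constant $C$, depending only on the covers, such that every node $X$ satisfies
\[
\sigma(X)\le w\qquad\text{and}\qquad\beta(X)\le w+C\,(w-\sigma(X)).
\]
\end{lemma}

\begin{proof}
We may assume $X\ne\emptyset$. Let $\Delta=w-\sigma(X)$ and $y=\min_iy_i$. For an atom $A$, a union $P$ of other atoms, and an index $i$ with $A\subseteq S_i$, define
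\[
c_i(A,P)=h_{e_i}(A\mid P\cap S_i),\qquad c(A,P)=\min_{i:\,A\subseteq S_i}c_i(A,P).
\]
Take any ordering $A_1,\dots,A_q$ of the atoms, and let $P_j=A_1\cup\dots\cup A_{j-1}$. Adding the atoms in this order, each by its cheapest index, is a plan. Therefore
\begin{equation}\label{eq:chain}
\sigma(X)\le\sum_jc(A_j,P_j)\le\sum_j\ \sum_{i:\,A_j\subseteq S_i}y_i\,c_i(A_j,P_j)=\sum_iy_i\,h_{e_i}(S_i)\le w .
\end{equation}
The second inequality holds because the weights at each atom sum to one. The equality follows by telescoping.

It follows that the nonnegative numbers $y_i\,(c_i(A_j,P_j)-c(A_j,P_j))$ sum to at most $\Delta$. Every pair $(A,P)$ occurs in some ordering, so we always have
\[
c_i(A,P)\le c(A,P)+\Delta/y .
\]

Now let $A'\ne A$ be another atom. The index sets $\{i:A\subseteq S_i\}$ and $\{i:A'\subseteq S_i\}$ differ, and both have weight one. So neither contains the other, and some $S_i$ contains $A$ and is disjoint from $A'$. For this $i$,
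\[
c(A,P)\le c_i(A,P)=c_i(A,P\cup A')\le c(A,P\cup A')+\Delta/y .
\]
We have $h_{e_A}(A)\le c(A,\emptyset)+\Delta/y$. Adding the predecessors of $A_j$ one at a time then gives $h_{e_{A_j}}(A_j)\le c(A_j,P_j)+q\Delta/y$. Summing over $j$ and using~\eqref{eq:chain}, we obtain $\beta(X)\le w+q^2\Delta/y$.
\end{proof}

For a link $X$ adjacent to a bag $B$, put
\[
\varphi(B,X)=\sum_{A\text{ atom of }B}h_{e_A}(A\mid A\cap X).
\]
A plan for $X$ extends to a plan for $B$ by the steps $(e_A,A\cap X,A)$. The steps $(e_A,\emptyset,A\cap X)$ form a plan for $X$. Thus
\begin{equation}\label{eq:link}
\sigma(X)\le\sigma(B)\le\sigma(X)+\varphi(B,X),\qquad \sigma(X)\le\beta(B)-\varphi(B,X).
\end{equation}

\subsection{Light and heavy nodes}

Let $T$ be the number of nodes in the tree. Let $L$ bound the lengths of the programs built below. The construction will show that $L$ depends only on $T$ and $k$. For $0<\delta\le1$, use the constant of Theorem~\ref{thm:gates} to define
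\[
\gamma(\delta)=\frac{\delta}{4kw},\qquad \zeta(\delta)=\eps(L,\gamma(\delta)),\qquad \xi(\delta)=\frac{\zeta(\delta)}{2(T+1)(C+1)} .
\]
Let $\delta_0=\min\{1,(w-1)/2\}$ and $\delta_{j+1}=\xi(\delta_j)$. One of the $T+1$ intervals $(\delta_{j+1},\delta_j]$, for $0\le j\le T$, contains none of the $T$ numbers $w-\sigma(X)$. Fix such a $j$, and write $\delta,\gamma,\zeta,\xi$ for $\delta_j$ and its three associated constants. Note that $(C+1)\xi\le\delta/2$.

Every node $X$ is now either \emph{light}, meaning $\sigma(X)<w-\delta$, or \emph{heavy}, meaning $\sigma(X)\ge w-\xi$. The root and the leaf links are light, since they have $\sigma\le1$. By~\eqref{eq:link}, the neighbors of a heavy link are heavy.

\begin{lemma}\label{lem:heavy}
Every heavy node $X$ has $w-\xi\le\beta(X)\le w+C\xi$. Moreover, let $B$ be a heavy bag and $X$ an adjacent link.
\begin{enumerate}
\item[(a)] If $X$ is light, then some atom $A$ of $B$ has $h_{e_A}(A\mid A\cap X)\ge\delta/(2k)$.
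\item[(b)] If $X$ is heavy, then $\varphi(B,X)\le(C+1)\xi$. For each atom $A$ of $B$, the atoms $A'$ of $X$ that lie in $A$ satisfy $\sum_{A'}h_{e_{A'}}(A')\le1+(C+1)\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:box} and $\sigma\le\beta$. In case (a), \eqref{eq:link} gives $\varphi(B,X)\ge\delta-\xi\ge\delta/2$, and there are at most $k$ atoms. In case (b), it gives $\varphi(B,X)\le\beta(B)-\sigma(X)\le(C+1)\xi$.

For the last claim, consider the plan that adds $A\cap X$ in one step using $e_A$, and adds the other atoms of $X$ separately. It shows that $\sigma(X)\le1+\beta(X)-\sum_{A'}h_{e_{A'}}(A')$.
\end{proof}

\subsection{The dynamic program}

Let $D_X=\Lambda_X$ if $X$ is light, and $D_X=\Omega_X$ if $X$ is heavy. Every answer $x$ has $x_X\in D_X$ for all $X$, so imposing these conditions does not change the sum. Define functions $\mu_X$, equal to zero outside $D_X$, by the following rules on $D_X$:
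\begin{align*}
\mu_e(x)&=f_e(x)&&\text{for the leaf link of }e,\\
\mu_B(x)&=\prod_{X\text{ child of }B}\mu_X(x_X)&&\text{for a bag }B,\\
\mu_X(x')&=\sum_{x\in D_B:\ x_X=x'}\mu_B(x)&&\text{for a link }X\text{ with child }B .
\end{align*}
This is the usual dynamic program on a tree decomposition, and its value at the root is the required sum. For light nodes we store $\mu_X$ as a table. For heavy nodes we store it as a sum of $\gamma$-programs on
\[
p=\lceil(w+C\xi)\log N\rceil+2k
\]
bits. Here $w\log N\le p\le2w\log N$, and $M=2^p=O(N^{w+C\xi})$.

To encode $\Omega_X$, give each atom $A$ a \emph{field} of $h_{e_A}(A)\log N+2$ bits. This number is an integer. By~\eqref{eq:degree}, the field is large enough to number the tuples of $\pi_AR_{e_A}$. By Lemma~\ref{lem:heavy}, the fields fit into $p$ bits and leave at most $(C+1)\xi\log N+O(1)$ bits unused. Unused bits are zero in a valid encoding. A function on $\Omega_X$ becomes a vector that vanishes outside the valid encodings. The positions of the fields do not matter, since we can conjugate a whole program by a permutation of the positions.

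A gate with at least $(\delta/2k)\log N$ idle bits is a $\gamma$-gate. Since $w-1\ge2\delta$, so is every gate with at most $(1+\delta)\log N$ non-idle bits. Each gate below meets one of these conditions, and its table can be built in time $\Ot(M^{1-\gamma})$.

Given a link $X$ and an atom $A$ of an adjacent heavy bag, number the extensions in $\pi_AR_{e_A}$ of each tuple of $\pi_{A\cap X}R_{e_A}$. We call this number the \emph{rank} of the extension. By~\eqref{eq:degree}, it fits into $h_{e_A}(A\mid A\cap X)\log N+1$ bits.

\begin{lemma}\label{lem:lightlink}
Let $X$ be a light link adjacent to a heavy bag $B$. Let $v$ be a function on $\Omega_B$ given by a $\gamma$-program.
\begin{enumerate}
\item[(a)] Given a table for $\mu_X$, three more gates produce the function $x\mapsto v(x)\mu_X(x_X)$.
\item[(b)] If the program has length less than $L$, we can tabulate $x'\mapsto\sum_{x:\,x_X=x'}v(x)$ in time $O(M^{1-\zeta})$.
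\end{enumerate}
\end{lemma}

\begin{proof}
Take the atom $A$ from Lemma~\ref{lem:heavy}(a). Re-encode its field as a number for $x_{A\cap X}$, using $h_{e_A}(A\cap X)\log N+1$ bits, followed by the rank of $x_A$. The two encodings have the same length, so this is a permutation gate on the field. Afterwards, $x_X$ is determined by the bits outside the rank, and the rank has at least $(\delta/2k)\log N$ bits.

For (a), multiplication by $\mu_X(x_X)$ is now a diagonal gate for which the rank bits are idle. We apply it and undo the re-encoding. For (b), we sum over the rank bits by Theorem~\ref{thm:gates}. The result has at most $M^{1-\gamma}$ entries, and we add together those with the same $x_X$.
\end{proof}

\begin{lemma}\label{lem:heavylink}
Let $X$ be a heavy link adjacent to a bag $B$. Let $Z$ be the $\Omega_X\times\Omega_B$ matrix with $Z(x',x)=1$ if $x_X=x'$, and zero otherwise. On encoded vectors, and up to the positions of the fields, each of $Z$ and $Z\tr$ is a sum of $O(N^{(C+1)\xi})$ products of at most $k$ $\gamma$-gates.
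\end{lemma}

\begin{proof}
Fix a rank for every atom $A$ of $B$. There are at most $2^kN^{\varphi(B,X)}=O(N^{(C+1)\xi})$ choices, and they partition the ones of $Z$. For each choice, the corresponding part of $Z$ is a tensor product of partial injections, one for each $A$. The injection for $A$ maps $x_A$ to $x_{A\cap X}$, provided that $x_A$ has the chosen rank and $x_{A'}\in\pi_{A'}R_{e_{A'}}$ for every atom $A'\subseteq A$ of $X$.

This injection replaces the field of $A$ by the fields of these atoms $A'$. We first apply the injections that do not increase the number of bits in use, setting the freed bits to zero. We then apply the others, each of which takes the extra bits it needs from the unused zero bits. There are enough, since the final encoding fits into $p$ bits.

Each step is a monomial matrix. By Lemma~\ref{lem:heavy}(b), it involves at most $(1+(C+1)\xi)\log N+2k\le(1+\delta)\log N$ bits, so it is a $\gamma$-gate. For $Z\tr$, apply the transposed gates in the reverse order.
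\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:join}]
Process the tree from the leaves to the root. All links adjacent to a light bag are light. So the tables for a light bag and for its parent link are computed directly, as are those for the leaf links. This takes time $\Ot(N+N^{w-\delta})$.

At a heavy bag $B$, start with the indicator vector of the valid encodings. It has a program with one diagonal gate for each field and one for the unused bits. For each light child, apply Lemma~\ref{lem:lightlink}(a). For each heavy child $X$, use Lemma~\ref{lem:heavylink} to express $Z\tr\mu_X$ as a sum of programs. Multiply it in by expanding the sums and applying Lemma~\ref{lem:product}. This gives $\mu_B$.

If the parent link of $B$ is heavy, its function is $Z\mu_B$, and we use Lemma~\ref{lem:heavylink} again. If it is light, we apply Lemma~\ref{lem:lightlink}(b) to each program, add the results, and restrict to the list of that link.

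The lengths of all programs are bounded in terms of $T$ and $k$, which fixes $L$. Each tree edge multiplies the number of programs by at most $O(N^{(C+1)\xi})$. So every sum has $O(N^{T(C+1)\xi})$ programs, and the work at heavy nodes is
\[
\Ot\big(N^{T(C+1)\xi}M^{1-\zeta}\big)\le\Ot\big(N^{w-\zeta+(T+1)(C+1)\xi}\big)=\Ot\big(N^{w-\zeta/2}\big).
\]
The number $\delta$ is one of the constants $\delta_0,\dots,\delta_T$, which do not depend on the input. Hence all our exponents are below $w$ by a fixed positive amount. Summing over the polylogarithmically many choices of classes proves the theorem.
\end{proof}

\section{Counting patterns}\label{sec:patterns}

Let $H$ have $k$ vertices, and let $\vec G$ be an acyclic orientation of $G$ with outdegrees at most $\kappa$. Every homomorphism from $H$ to $G$ determines an acyclic orientation of $H$. So $\Hom_H(G)$ is the sum, over the acyclic orientations $\vec H$, of the number of homomorphisms from $\vec H$ to $\vec G$.

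Let $\cQ(\vec H)$ be the hypergraph on $V(H)$ with a hyperedge $\Reach(s)$ for each source $s$. As the table of this hyperedge, take all homomorphisms to $\vec G$ from the subgraph induced by $\Reach(s)$. There are at most $N=n(\kappa+1)^k$ of them, and we can list them in time $\Ot(N)$ by following a spanning out-tree from $s$. Every arc of $\vec H$ lies within some hyperedge. Hence the answers to this join are exactly the homomorphisms from $\vec H$ to $\vec G$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a DAG-tree decomposition of $\vec H$ of width at most $\tau$, and replace each node $B$ by $\Reach(B)$. This is a tree decomposition of $\cQ(\vec H)$ in which each bag is covered by at most $\tau$ hyperedges. Since $\tau>1$, Theorem~\ref{thm:join} counts the answers in time $O(N^{\tau-\eps})$. Summing over the orientations gives $\Hom_H(G)$.

Finally, $\Sub_H(G)$ is a fixed rational linear combination of the numbers $\Hom_{H'}(G)$, with $H'$ in the spasm of $H$~\cite{CDM}. This gives the second statement.
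\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apex}]
Let $u$ be the given vertex. Fix an acyclic orientation $\vec H$, and let $Y=\Reach(u)$. The graph $H-Y$ has no induced cycle of length six or more, so each of its components has DAG-treewidth one~\cite{BPS}. Thus $\cQ(\vec H-Y)$ has a tree decomposition in which each bag is a single hyperedge. If $H-Y$ is empty, use one empty bag.

No arc leaves $Y$. So the sources of $\vec H-Y$ are the sources of $\vec H$ outside $Y$, and the hyperedge of such a source $s$ is $\Reach(s)\setminus Y$. Adding $Y$ to every bag therefore gives a tree decomposition of $\cQ(\vec H)$. The set $Y$ lies in the hyperedge of any source that reaches $u$. Hence $\fhw(\cQ(\vec H))\le2$, and Theorem~\ref{thm:join} applies.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AHS} M. Abo Khamis, X. Hu, and D. Suciu. Fast matrix multiplication meets the submodular width. \emph{PODS}, 2025.
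\bibitem{ANS} M. Abo Khamis, H. Q. Ngo, and D. Suciu. What do Shannon-type inequalities, submodular width, and disjunctive Datalog have to do with one another? \emph{PODS}, 2017.
\bibitem{ALPPW} J. Alman, B. Li, N. Pant, K. Pratt, and R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082.
\bibitem{AV} J. Alman and V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
\bibitem{AYZ} N. Alon, R. Yuster, and U. Zwick. Finding and counting given length cycles. \emph{Algorithmica} 17, 1997.
\bibitem{AGM} A. Atserias, M. Grohe, and D. Marx. Size bounds and query plans for relational joins. \emph{SIAM J. Comput.} 42, 2013.
\bibitem{Be} V. E. Bene\v{s}. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.
\bibitem{BGLSS} S. K. Bera, L. Gishboliner, Y. Levanzov, C. Seshadhri, and A. Shapira. Counting subgraphs in degenerate graphs. \emph{J. ACM} 69, 2022.
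\bibitem{BPS} S. K. Bera, N. Pashanasangi, and C. Seshadhri. Near-linear time homomorphism counting in bounded degeneracy graphs: the barrier of long induced cycles. \emph{SODA}, 2021.
\bibitem{Br} M. Bressan. Faster algorithms for counting subgraphs in sparse graphs. \emph{Algorithmica} 83, 2021.
\bibitem{BLR} M. Bressan, M. Lanzinger, and M. Roth. The complexity of pattern counting in directed graphs, parameterised by the outdegree. \emph{STOC}, 2023.
\bibitem{BR} M. Bressan and M. Roth. Exact and approximate pattern counting in degenerate graphs: new algorithms, hardness results, and complexity dichotomies. \emph{FOCS}, 2021.
\bibitem{BG} K. Bringmann and E. Gorbachev. A fine-grained classification of subquadratic patterns for subgraph listing and friends. \emph{STOC}, 2025.
\bibitem{CIMY} T. M. Chan, R. Itakura, Z. Ma, and Y. Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813.
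\bibitem{CN} N. Chiba and T. Nishizeki. Arboricity and subgraph listing algorithms. \emph{SIAM J. Comput.} 14, 1985.
\bibitem{COS} R. Cole, K. Ost, and S. Schirra. Edge-coloring bipartite multigraphs in $O(E\log D)$ time. \emph{Combinatorica} 21, 2001.
\bibitem{CDM} R. Curticapean, H. Dell, and D. Marx. Homomorphisms are a good basis for counting small subgraphs. \emph{STOC}, 2017.
\bibitem{EFKY} D. Ellis, E. Friedgut, G. Kindler, and A. Yehudayoff. Geometric stability via information theory. \emph{Discrete Analysis}, 2016.
\bibitem{GLSY} L. Gishboliner, Y. Levanzov, A. Shapira, and R. Yuster. Counting homomorphic cycles in degenerate graphs. \emph{ACM Trans. Algorithms} 19, 2023.
\bibitem{GM} M. Grohe and D. Marx. Constraint solving via fractional edge covers. \emph{ACM Trans. Algorithms} 11, 2014.
\bibitem{Hr} P. Hrube\v{s}. A subquadratic upper bound on sum-of-squares composition formulas. \emph{CCC}, 2024.
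\bibitem{LR} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.} 23, 1983.
\bibitem{Marx} D. Marx. Tractable hypergraph properties for constraint satisfaction and conjunctive queries. \emph{J. ACM} 60, 2013.
\bibitem{MB} D. W. Matula and L. L. Beck. Smallest-last ordering and clustering and graph coloring algorithms. \emph{J. ACM} 30, 1983.
\bibitem{NPRR} H. Q. Ngo, E. Porat, C. R\'e, and A. Rudra. Worst-case optimal join algorithms. \emph{J. ACM} 65, 2018.
\bibitem{PS} D. Paul-Pena and C. Seshadhri. Subgraph counting in subquadratic time for bounded degeneracy graphs. arXiv:2410.08376.
\bibitem{St} V. Strassen. Gaussian elimination is not optimal. \emph{Numer. Math.} 13, 1969.
\bibitem{kwise} Rectangular $k$-wise matrix multiplication, triangle listing, and unified fine-grained refutations. arXiv:2612.27091.
\bibitem{dual} Subquadratic time matrix multiplication data structures beyond the dual exponent, with applications. arXiv:2612.46974.
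\end{thebibliography}

\appendix
\section{Proofs of Section~\ref{sec:prelim}}

\subsection{Proof of Lemma~\ref{lem:route}}

A bipartite multigraph of maximum degree $d$ has a proper edge coloring with $d$ colors, which can be found in near-linear time~\cite{COS}. Applied to the nonzero entries of the matrix, this proves (a).

Part (b) is the Bene\v{s} network~\cite{Be}. The case $r=1$ is trivial. Given a permutation $\pi$ of $[s]\times[s]^{r-1}$, form a bipartite multigraph on two copies of $[s]^{r-1}$. For each point $x$, it has an edge from the last $r-1$ coordinates of $x$ to those of $\pi(x)$. This graph is $s$-regular, so we can color its edges properly with $s$ colors.

We now apply $\pi$ in three stages. First replace the first coordinate of each point by the color of its edge. Then apply the perfect matching of that color to the other coordinates. Finally, set the first coordinate to that of the destination. Each stage is a permutation. The middle stage consists of $s$ permutations of $[s]^{r-1}$, which we factor recursively. \qed

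\subsection{Proof of Lemma~\ref{lem:color}}

We use the method of conditional expectations. For a partial coloring, let $n(F,a)$ be the number of elements of the set $F$ with color $a$, and let $u(F)$ be the number of its uncolored elements. Put
\[
\Phi=\sum_{F,a}2^{n(F,a)}(1+1/Q)^{u(F)} .
\]
Initially $\Phi\le mQe^{d/Q}$. Giving an uncolored element a uniformly random color leaves $\Phi$ unchanged in expectation. So some color does not increase $\Phi$, and we find one by examining the terms for the sets that contain the element.

Floating-point arithmetic with $O(\log(mdQ))$ bits makes this choice up to a factor $1+1/(md)$ in $\Phi$. Over all elements, this loses a constant factor. At the end, $2^{n(F,a)}\le\Phi=O(mQe^{d/Q})$ for all $F$ and $a$. \qed

\subsection{Proof of Lemma~\ref{lem:code}}

Choose the images of the basis vectors greedily, each at Hamming distance more than $\theta/4$ from the span of the earlier ones. A ball of radius $\theta/4$ has at most $2^{0.82\theta}$ points. So at most $2^{\theta/8+0.82\theta}<2^\theta$ vectors are forbidden at any step. Exhaustive search finds a valid one within the stated time. \qed

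\end{document}
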